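\documentclass[a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb R)}
\newcommand{\fB}{\mathfrak B}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}\par\noindent}

\begin{document}

\begin{flushleft}
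{\Large\textbf{Canonical systems whose eigenvalues have clock spacing}}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:}
Truncate a two-dimensional canonical system at a point $t$ and let $t$ tend to the singular endpoint. We prove that the eigenvalues near an energy $\xi$ become equally spaced if and only if the spectral measure is asymptotically symmetric at $\xi$ and regularly varying there with index one. Nothing is assumed about norming constants or about the rate at which the gaps shrink. An equivalent condition is that the primitive of the Hamiltonian, normalised to determinant one, varies slowly. The theorem holds uniformly on compact sets of energies, and also at infinite energy. For orthogonal polynomials it is the converse of the Freud--Levin theorem: clock spacing of zeros is equivalent to sine kernel universality. It also identifies all measures on $[-1,1]$ that obey the spacing law of Erd\H os and Tur\'an. Finally, we show that the Bessel and Kummer universality classes are determined by the eigenvalues as well.}

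\section{Introduction}

Let $0<L\le\infty$ and $J:=\bigl(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\bigr)$. We study the \emph{canonical system}
\begin{equation}\label{cs}
 y'(t)=zJH(t)y(t),\qquad t\in(0,L).
\end{equation}
The Hamiltonian $H$ is real, positive semidefinite and locally integrable on $[0,L)$, with $\tr H>0$ a.e.\ and $\int_0^L\tr H=\infty$. Jacobi matrices, Sturm--Liouville equations, Dirac systems and strings are special cases; see \cite{dB,Rem}. Let $W=(w_{ij})$ solve $\partial_tW\,J=zWH$, $W(0,z)=I$, and let $\star$ denote the M\"obius action of a matrix. The \emph{Weyl coefficient} is $q_H(z):=\lim_{t\to L}W(t,z)\star i$, and the \emph{spectral measure} $\mu$ is the measure in its Herglotz representation. With the row vector $u:=(w_{21},w_{22})$, the \emph{Christoffel--Darboux kernel} is
\begin{equation}\label{kernel}
 K_t(z,w):=\frac{u(t,z)Ju(t,w)^T}{z-w}=\int_0^tu(s,z)H(s)u(s,w)^T\,ds .
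\end{equation}
For $b=(t,e)$ with $e\in\R^2\setminus\{0\}$, let $Z_b$ be the zero set of $z\mapsto u(t,z)e$. It consists of the eigenvalues of \eqref{cs} on $(0,t)$ under the conditions $y_1(0)=0$, $e^Ty(t)=0$.

Langer, Pruckner and Woracek \cite{LPW} asked how the asymptotics of $\mu$ are reflected in the system. Continuing work of Kasahara \cite{Ka} and of Eckhardt, Kostenko and Teschl \cite{EKT}, they characterised regularly varying asymptotics of $q_H$ at $i\infty$ in terms of the primitive of $H$. For the measure itself they obtained equivalences for every index except one, the index of Lebesgue measure. Eichinger, Luki\'c and Woracek \cite{ELW} treated finite energies $\xi$. They proved that regular variation of $\mu$ at $\xi$ is equivalent to a scaling limit of $K_t$ whose scale is a regularly varying function of $K_t(\xi,\xi)$.

A main reason for studying such limits is that they locate the eigenvalues. The basic case is \emph{clock spacing}, where the gaps near $\xi$ become equal. For orthogonal polynomials this question goes back to Erd\H os and Tur\'an \cite{ET}. By a theorem of Freud \cite{Fr}, rediscovered by Levin \cite{LL}, clock spacing follows from convergence of the kernel to the sine kernel. Ever weaker sufficient conditions were found in \cite{LS,Lu,To09,ALS,ELS,ELW}; see \cite{ELY} for two-sided Jacobi matrices. Much less is known about what the eigenvalues say about the measure. Breuer \cite{Br} showed that clock spacing does not imply absolute continuity. Mastroianni and Totik \cite{MT10} recovered the doubling property from bounds for the gaps together with bounds for the quadrature weights. To our knowledge, no characterisation of clock spacing was available.

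We give one in Theorem~\ref{main}. The difficulty is that one spectrum does not determine a system. In particular, it provides no bound for the rescaled measures or kernels, and the compactness arguments of \cite{LPW,ELW} cannot be started. We keep Kasahara's rescaling idea and the shift of energy used in \cite{ELS}, but restart the system at the point of truncation, where compactness is automatic. Sturm's separation theorem then excludes every degenerate limit, and the remaining limit can be computed. This is done in Section~\ref{sec:model}. The main theorems are deduced in Section~\ref{sec:proofs}, and scalar equations are treated in Section~\ref{sec:scalar}.

\subsection{The main theorem}

We first specify which boundary conditions are observed.

\begin{definition}
A set $\fB\subseteq(0,L)\times(\R^2\setminus\{0\})$ is a \emph{boundary family} if every $t\in(0,L)$ occurs in it and, for a.e.\ $t$, the matrix $H(t)$ is a finite sum of terms $c\,ee^T$ with $c\ge0$ and $(t,e)\in\fB$.
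\end{definition}

If $\det H=0$, then \emph{one} boundary condition for each $t$ suffices. For a Jacobi matrix the sets $Z_b$ are then the zeros of the orthogonal polynomials. For a Sturm--Liouville equation they are the Dirichlet spectra. For a diagonal $H$ one can take the two coordinate vectors.

\begin{notation}
We treat two regimes together.
\begin{itemize}[nosep]
\item \emph{Finite energy:} $a:=L$, $r_a:=0$, and $X\subseteq\R$ is non-empty and compact.
\item \emph{High energy:} $a:=0$, $r_a:=\infty$, and $X:=\{0\}$.
\end{itemize}
For $b=(t,e)$ and $b'=(t',e')$ we write $b\to a$ if $t\to a$, and $b\le b'$ if $t\le t'$. For $\xi\in X$ set
\[
 H^\xi(t):=W(t,\xi)H(t)W(t,\xi)^T,\quad M(t):=\int_0^tH^\xi(s)\,ds,\quad d(t):=\sqrt{\det M(t)},\quad N(t):=\frac{M(t)}{d(t)} .
\]
The dependence on $\xi$ is suppressed; note that $H^0=H$. We assume throughout that $d(t)>0$ for $t$ near $a$. This means that $\ran H$ is not a fixed line a.e.\ on $(0,t)$, and it does not depend on $\xi$. The points of $Z_b$ are labelled $\dots<x_{-1}<x_0\le\xi<x_1<\dots$.
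\end{notation}

\begin{theorem}\label{main}
Let $\fB$ be a boundary family. The following statements are equivalent, where all limits are uniform in $\xi\in X$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For each $j\in\mathbb Z$, the eigenvalue $x_j$ exists when $b\in\fB$ is close to $a$, and
\[
 x_1-x_0\to r_a,\qquad \frac{x_{j+1}-x_j}{x_1-x_0}\to1\qquad\text{as } b\to a,\ b\in\fB .
\]
\item For every bounded open interval $\Delta$,
\[
 \frac{\mu(\xi+r\Delta)}{\mu((\xi-r,\xi+r))}\to\frac{|\Delta|}2\qquad\text{as } r\to r_a .
\]
\item $\tr\bigl(N(t)^{-1}N(t')\bigr)\to2$ as $t,t'\to a$ with $d(t)\le d(t')\le2d(t)$.
\item There is $\tau=\tau(t,\xi)>0$ with $1/\tau\to r_a$ such that, locally uniformly in $z,w\in\C$,
\[
 \frac{K_t(\xi+z/\tau,\xi+w/\tau)}{K_t(\xi,\xi)}\to\frac{\sin\pi(z-w)}{\pi(z-w)}\qquad\text{as } t\to a .
\]
\end{enumerate}
If they hold, then {\rm(i)} holds for all boundary conditions, and
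\begin{equation}\label{spacing}
 x_{j+1}-x_j\sim\frac1\tau\sim\frac{\pi}{d(t)},\qquad
 K_t(\xi,\xi)\,\mu\Bigl(\Bigl(\xi-\frac1{2\tau},\xi+\frac1{2\tau}\Bigr)\Bigr)\to1 .
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[label={\rm(\alph*)}]
\item At a single point, (ii) says that $\mu((\xi,\xi+r))\sim\mu((\xi-r,\xi))$, that this function is regularly varying with index $1$ as $r\to r_a$, and, if $a=L$, that $\mu(\{\xi\})=0$. So clock spacing at a finite energy forces $\mu$ to have local dimension one there.
\item Condition (iii) says that $N$ is slowly varying, as a function of $d$, in the hyperbolic metric on positive matrices of determinant one. That $d$ is the natural parameter for $\IM q_H$ was found by Reiffenstein \cite{Rei}. For $a=0$, the equivalence (ii)$\Leftrightarrow$(iii) settles the symmetric case of the index left open in \cite[Section~5]{LPW}.
\item The essential new point is that (i) implies the other statements. The implication (iv)$\Rightarrow$(i) is the Freud--Levin theorem. At one finite energy, (ii)$\Rightarrow$(iv) is proved in \cite{ELW}, and so is (iv)$\Rightarrow$(ii) when the scale is assumed to be regularly varying. That assumption is now seen to be automatic. Our passage between (ii) and $q_H$ is in the spirit of \cite{AAN}.
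\end{enumerate}
\end{remark}

\subsection{The other universality classes}

Let $\beta>0$, $\kappa\ge0$ and $\gamma\in\R$, with $(\kappa,\gamma)\ne(0,0)$. The \emph{model} with these parameters is the entire row vector $\zeta=(A,B)$ determined by
\begin{equation}\label{ode}
 z\zeta'(z)=\zeta(z)(\Lambda-zPJ),\quad\zeta(0)=(1,0),\qquad
 \Lambda:=\begin{pmatrix}0&0\\ \gamma&1-\beta\end{pmatrix},\quad P:=\begin{pmatrix}\beta&0\\0&\kappa^2/\beta\end{pmatrix}.
\end{equation}
Its kernel is $K_*(z,w):=\zeta(z)J\zeta(w)^T/(z-w)$. Up to a dilation, these are the limit kernels of \cite[Definition~1.5]{ELW}: Kummer kernels if $\kappa>0$ and hard edge Bessel kernels if $\kappa=0$. For $\beta\in(0,2)\setminus\{1\}$ they belong to the power Hamiltonians solved in \cite[Section~3]{LPW}. The \emph{sine model} is $(\beta,\kappa,\gamma)=(1,\pi,0)$, for which $\zeta(z)=(\cos\pi z,\pi^{-1}\sin\pi z)$.

\begin{definition}\label{follow}
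The eigenvalues \emph{follow the model} $\zeta$ if there are numbers $\tau(b,\xi)>0$, defined for $b\in\fB$ near $a$ and $\xi\in X$, with the following two properties. First, $1/\tau\to r_a$ uniformly as $b\to a$. Second, every sequence $b_k\to a$, $\xi_k\in X$ has a subsequence along which $\tau(b_k,\xi_k)(Z_{b_k}-\xi_k)$ converges to the zero set of $\zeta f$ for some $f\in\ran P\setminus\{0\}$. Convergence of sets means vague convergence of their counting measures.
\end{definition}

Condition (i) in Theorem~\ref{main} implies that the eigenvalues follow the sine model with $\tau=1/(x_1-x_0)$.

\begin{theorem}\label{classes}
Let $a=L$ and $X=\{\xi\}$. If the eigenvalues follow the model with parameters $(\beta,\kappa,\gamma)$, then, with $\tau=\tau(b,\xi)$,
\begin{equation}\label{klimit}
 \frac{K_t(\xi+z/\tau,\xi+w/\tau)}{K_t(\xi,\xi)}\to K_*(z,w)\qquad\text{as } b=(t,e)\to L,
\end{equation}
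locally uniformly. Moreover,
\begin{equation}\label{rv}
 \mu((\xi-r,\xi+r))\text{ is regularly varying at }0\text{ with index }\beta,\qquad
 \lim_{r\to0}\frac{\mu((\xi-r,\xi))}{\mu((\xi,\xi+r))}=e^{\pi\beta\gamma/\kappa}.
\end{equation}
For $\kappa=0$ the last value is read as $0$ if $\gamma<0$ and as $\infty$ if $\gamma>0$. If $\kappa>0$, then conversely \eqref{rv} implies that the eigenvalues follow the model.
\end{theorem}

The converse part is due to \cite{ELW}; the passage from the eigenvalues to \eqref{klimit} and \eqref{rv} is new.

\subsection{Corollaries and examples}

Let $p_n$ be the orthonormal polynomials of a probability measure $\mu$, and let $K_n(z,w)=\sum_{j<n}p_j(z)p_j(w)$.

\begin{corollary}\label{oprl}
Assume that $\mu$ has infinite support and a determinate moment problem.
\begin{enumerate}[label={\rm(\alph*)}]
\item For $\xi\in\R$ the following are equivalent.
\begin{itemize}[nosep]
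\item There are $\tau_n\to\infty$ such that the zeros of $p_n$, labelled from $\xi$, satisfy $\tau_n(x_{j+1}-x_j)\to1$ for every $j\in\mathbb Z$.
\item There are $\tau_n\to\infty$ such that $K_n(\xi+z/\tau_n,\xi+w/\tau_n)/K_n(\xi,\xi)$ converges locally uniformly to the sine kernel.
\item $\mu(\{\xi\})=0$, and $\mu((\xi,\xi+r))\sim\mu((\xi-r,\xi))$ is regularly varying at $0$ with index $1$.
\end{itemize}
\item Let $\mu$ be supported in $[0,\infty)$, let $x_{1,n}<x_{2,n}<\dots$ be the zeros of $p_n$, and let $j_{\nu,k}$ be the positive zeros of the Bessel function $J_\nu$. Then $\mu([0,r))$ is regularly varying at $0$ with index $\beta>0$ if and only if $x_{1,n}\to0$ and $x_{k,n}/x_{1,n}\to j_{\beta-1,k}^2/j_{\beta-1,1}^2$ for all $k$.
\end{enumerate}
\end{corollary}

Erd\H os and Tur\'an \cite{ET} proved the spacing law below for a class of continuous positive weights. We can now say exactly when it holds.

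\begin{corollary}\label{ETcor}
Let $\mu$ have infinite support in $[-1,1]$. Write the zeros of $p_n$ as $\cos\theta_{k,n}$, where $0=:\theta_{0,n}<\theta_{1,n}<\dots<\theta_{n,n}<\theta_{n+1,n}:=\pi$. The following statements are equivalent.
\begin{enumerate}[label={\rm(\alph*)}]
\item For every compact $Y\subseteq(0,\pi)$ we have $n(\theta_{k+1,n}-\theta_{k,n})\to\pi$, uniformly over those $k$ for which $[\theta_{k,n},\theta_{k+1,n}]$ meets $Y$.
\item $\mu((x,x+r))/\mu((x-r,x))\to1$ as $r\to0$, locally uniformly for $x\in(-1,1)$.
\end{enumerate}
\end{corollary}

Measures with property (b) are called symmetric. They can be singular \cite{AAN}.

\begin{example}
If $\det H>0$, one boundary condition is not enough. For $H(t)=\diag((1+t)^2,(1+t)^{-2})$ on $(0,\infty)$ one checks that $w_{21}(t,z)=-\sin(tz)/(1+t)$. So the eigenvalues for $e=(1,0)^T$ are exactly $\pi k/t$, $k\in\mathbb Z$. But $\mu(\{0\})=1$, and (ii) fails at $\xi=0$.
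\end{example}

\section{Preliminaries}

\subsection{Hamiltonians and their eigenvalues}

We use two standard facts; see \cite{dB,Rem} and \cite[Section~2.1]{LPW}.
\begin{enumerate}[label=(F\arabic*)]
\item Every Hamiltonian can be reparameterised so that $\tr H=1$ on $(0,\infty)$. The set of these Hamiltonians is compact with respect to locally uniform convergence of primitives. Such convergence implies that $W$ converges locally uniformly in $(t,z)$, and it is equivalent to locally uniform convergence of the Weyl coefficients.
\item The entries of $W(t,\cdot)$ are real entire functions of bounded type in both half-planes, and $W(t,\cdot)$ has exponential type $\int_0^t\sqrt{\det H}$.
\end{enumerate}
Two real entire functions of bounded type in both half-planes that have the same zeros are proportional. Indeed, their quotient has the form $e^{c+ic'z}$ with $c'\in\R$, and it is real.

For real $x$ write $u(t,x)=|u|(-\sin\theta,\cos\theta)$, with $\theta=\theta(t,x)$ continuous and $\theta(0,x)=0$. Then
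\[
 \partial_t\theta=x\,uHu^T/|u|^2,\qquad\partial_x\theta=K_t(x,x)/|u|^2 .
\]
If $d(t)>0$, then $\partial_x\theta>0$, and $w_{22}/w_{21}$ is a non-constant Nevanlinna function. So the eigenvalues are real and simple. Their number in a bounded interval differs by at most $1$ from the increment of $\theta(t,\cdot)/\pi$.

\begin{lemma}[Sturm]\label{sturm}
Let $b\le b'$, with arbitrary boundary vectors. An interval that contains $n$ points of $Z_b$ contains at least $n-1$ points of $Z_{b'}$.
\end{lemma}

\begin{proof}
Let $x\le x'$ be the extreme ones among the $n$ points. Then $\theta(t,x')\ge\theta(t,x)+(n-1)\pi$. The right-hand side of the differential equation for $\theta$ is $\pi$-periodic in $\theta$ and non-decreasing in $x$. Hence the inequality persists for all $t'\ge t$.
\end{proof}

\subsection{Rescaling Hamiltonians}\label{sec:rescale}

For $\xi\in\R$, $r>0$ and $R\in\SL$ set $\widetilde H:=rRH^\xi R^T$. By Weyl's alternative its trace has infinite integral. Differentiation shows that its fundamental solution is $RW(t,\xi+rz)W(t,\xi)^{-1}R^{-1}$. Hence
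\begin{equation}\label{qscale}
 q_{\widetilde H}(z)=R\star q_H(\xi+rz).
\end{equation}
Put
\[
 \tilde u(t,z):=u(t,\xi+rz)W(t,\xi)^{-1}R^{-1},\qquad\tilde e:=RW(t,\xi)e\quad\text{for }(t,e)\in\fB .
\]
Then $\partial_t\tilde u=-z\tilde u\widetilde HJ$, the pairs $(t,\tilde e)$ form a boundary family for $\widetilde H$, and
\begin{equation}\label{uscale}
 \tilde u(t,z)\tilde e=u(t,\xi+rz)e,\qquad
 \frac{\tilde u(t,z)J\tilde u(t,w)^T}{z-w}=rK_t(\xi+rz,\xi+rw).
\end{equation}
If $R$ is upper triangular, then $R_{22}\tilde u$ is the second row of the fundamental solution of $\widetilde H$. In that case the spectral measure of $\widetilde H$ is $\mu(\xi+r\,\cdot\,)/(rR_{22}^2)$.

The function $d$ is continuous and non-decreasing, and $1/d(t)\to r_a$ as $t\to a$. For $a=L$ this follows from $\tr M(t)\to\infty$, and it is uniform on $X$ by Dini's theorem.

\section{The model situation}\label{sec:model}

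\subsection{The model functions}

The system \eqref{ode} is solved by the following functions, which are those of \cite[Definition~1.5]{ELW}. If $\kappa=0$, then $A(z)={}_0F_1(\beta;\beta\gamma z)$ and $B(z)=z\,{}_0F_1(\beta+1;\beta\gamma z)$. If $\kappa>0$, then, with $\alpha:=\frac{\beta-1}2+\frac{i\beta\gamma}{2\kappa}$,
\begin{align*}
 A(z)&=\tfrac12e^{i\kappa z}\bigl[{}_1F_1(\alpha;\beta;-2i\kappa z)+{}_1F_1(\alpha+1;\beta;-2i\kappa z)\bigr],\\
 B(z)&=ze^{i\kappa z}\,{}_1F_1(\alpha+1;\beta+1;-2i\kappa z).
\end{align*}

\begin{lemma}\label{model}
\begin{enumerate}[label={\rm(\alph*)}]
\item $K_*(0,0)=1$ and $K_*(z,\bar z)>0$ for all $z$. For $f\in\R^2\setminus\{0\}$ the zeros of $\zeta f$ are real and simple, and they interlace for linearly independent $f$.
\item Each $\zeta f$ is of bounded type in both half-planes and has exponential type $\kappa$. Its number of zeros in $[-\rho,\rho]$ is asymptotic to $c\rho^\nu$, where $c>0$ and $\nu\in\{1,\frac12\}$ do not depend on $f$.
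\item If $f\in\ran P\setminus\{0\}$, then $K_*(iy,-iy)=o(|\zeta(iy)f|^2)$ as $y\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating $t^{\beta-1}\zeta(tz)J\zeta(tw)^T$ with the help of \eqref{ode} gives
\[
 K_*(z,w)=\int_0^1t^{\beta-1}\zeta(tz)P\zeta(tw)^T\,dt .
\]
This yields (a). Part (b) follows from the large-argument asymptotics of Bessel and Kummer functions \cite[Chapters~10 and 13]{NIST}. These also show that $B(iy)/A(iy)$ tends to $i\beta/\kappa$ if $\kappa>0$, and is $O(\sqrt y)$ if $\kappa=0$. Since $K_*(iy,-iy)=|A(iy)|^2\,y^{-1}\IM(B/A)(iy)$, we obtain (c).
\end{proof}

Let $V_\sigma$ be the real span of $A(\sigma\,\cdot)$ and $B(\sigma\,\cdot)$, for $\sigma>0$. By (b), a non-zero function lies in at most one $V_\sigma$. Since $B/A$ is not rational, the functions $A,B,zA,zB$ are linearly independent.

\begin{lemma}[Freud--Levin]\label{FL}
Let $\kappa>0$. If \eqref{klimit} holds uniformly on $X$ with some $\tau$ such that $1/\tau\to r_a$, then the eigenvalues follow the model, for all boundary conditions.
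\end{lemma}

\begin{proof}
For real $x$, the zeros of $(z-x)K_t(z,x)$ form the set $Z_{(t,e)}$ that contains $x$. Take $x=\xi$. By Hurwitz's theorem and Lemma~\ref{sturm}, each $Z_b$ contains a point $x$ for which $\tau(x-\xi)$ stays bounded. If $\tau(x-\xi)\to x_*$ along a subsequence, then $\tau(Z_b-\xi)$ converges to the zero set of $(z-x_*)K_*(z,x_*)=\zeta(z)J\zeta(x_*)^T$.
\end{proof}

\subsection{Comparing scales}

In the rest of this section we assume that the eigenvalues follow the model $\zeta$. All $b$'s belong to $\fB$. We fix $b_k=(t_k,e_k)\to a$ and $\xi_k\in X$, and we write $\tau(b):=\tau(b,\xi_k)$ and $\tau_k:=\tau(b_k)$.

\begin{lemma}\label{scales}
\begin{enumerate}[label={\rm(\alph*)}]
\item If $b_k'\ge b_k$ and $b_k'\to a$, then $\liminf\tau(b_k')/\tau_k\ge1$.
\item For every $\lambda>1$ there are $b_k'\ge b_k$ with $b_k'\to a$ and $\tau(b_k')/\tau_k\to\lambda$.
\end{enumerate}
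\end{lemma}

\begin{proof}
We begin with an observation. Let $b_k',b_k''\to a$. Suppose that, for every $\rho$ and all large $k$, the number of points of $Z_{b_k''}$ in $\xi_k+[-\rho,\rho]/\tau(b_k')$ is at least that of $Z_{b_k'}$ minus $3$. Then $\liminf\tau(b_k'')/\tau(b_k')\ge1$. For otherwise the ratio is at most some $\lambda<1$ along a subsequence, and Lemma~\ref{model}(b) gives $c(\lambda\rho)^\nu\ge(c+o(1))\rho^\nu$ as $\rho\to\infty$. Together with Lemma~\ref{sturm}, this proves (a).

For (b), let $s_k$ be the infimum of the times of those $b\ge b_k$ that satisfy $\tau(b)\ge\lambda\tau_k$. Since $1/\tau\to r_a$, such $b$ exist and $s_k\to a$. There are $b_k',b_k''\ge b_k$, at times arbitrarily close to $s_k$, with $\tau(b_k'')<\lambda\tau_k\le\tau(b_k')$. Choose the two times so close that the corresponding functions $\theta$ differ by less than $1$ on $\xi_k+[-k,k]/\tau_k$. The eigenvalue counts on subintervals then differ by at most $3$, and the observation gives $\tau(b_k')/\tau_k\to\lambda$.
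\end{proof}

\subsection{Rigidity of the limit}

The next proposition is the core of the paper.

\begin{proposition}\label{rigid}
After passing to a subsequence, there exist a constant $c>0$, matrices $R_k\in\SL$, and real functions $g_k$, analytic and zero-free on discs that exhaust $\C$, with the following property. If $b_k'=(t_k',e_k')\ge b_k$, $b_k'\to a$ and $\tau(b_k')/\tau_k\to\lambda<\infty$, possibly along a further subsequence, then
\begin{equation}\label{rigidK}
 \frac{K_{t_k'}(\xi_k+z/\tau_k,\xi_k+w/\tau_k)}{\tau_k\,g_k(z)g_k(w)}\to c\lambda^\beta K_*(\lambda z,\lambda w)
\end{equation}
locally uniformly. For the sine model we have in addition, with $M$ taken at the energy $\xi_k$,
\begin{equation}\label{rigidM}
 \tau_k^{-1}R_k\bigl(M(t_k')-M(t_k)\bigr)R_k^T\to\pi(\lambda-1)I .
\end{equation}
\end{proposition}

\begin{proof}\leavevmode
\step1{We construct a limit system.}
Rescale as in Section~\ref{sec:rescale} with $\xi=\xi_k$, $r=1/\tau_k$ and $R=R_k$, and call the results $H_k$ and $u_k$. The group $\SL$ acts transitively on pairs consisting of a point of the upper half-plane and a boundary point. So we can choose $R_k$ such that $\tilde e_k$ is a multiple of $(1,0)^T$ and
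\[
 u_k(t_k,z)=\varphi_k(z)\,(1,m_k(z)),\qquad m_k(i)=i .
\]
Here $m_k$ is a Nevanlinna function, and the zero set of $\varphi_k$ is $\tau_k(Z_{b_k}-\xi_k)$.

Pass to a subsequence along which these zeros, say $z_{j,k}$, converge to the zeros $z_j$ of some $\zeta f_0$, and along which $m_k$ converges to a Nevanlinna function $m$ with $m(i)=i$. The poles of $m_k$ are the $z_{j,k}$, so $m_k\to m$ locally uniformly off the points $z_j$. Let
\[
 \psi_k(z):=\zeta(z)f_0\prod_{|z_j|<\rho_k}\frac{z-z_{j,k}}{z-z_j},\qquad g_k:=\frac{\varphi_k}{\psi_k}.
\]
If $\rho_k\to\infty$ slowly enough, then $\psi_k\to\zeta f_0$ locally uniformly, and $g_k$ is analytic and zero-free on discs that exhaust $\C$. By the maximum principle, $u_k(t_k,\cdot)/g_k=\psi_k\,(1,m_k)$ converges locally uniformly in $\C$ to $(\zeta f_0)(1,m)$.

On $[t_k,L)$ use the parameter $s=\int_{t_k}^t\tr H_k\in[0,\infty)$; we call it the \emph{position}. By (F1) we may assume that the reparameterised Hamiltonians converge to some $H_\infty$ with $\tr H_\infty=1$. Then $u_k/g_k$ converges, locally uniformly in $(s,z)$, to the solution $v$ of
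\begin{equation}\label{vode}
 \partial_sv=-z\,vH_\infty J,\qquad v(0,\cdot)=(\zeta f_0)(1,m).
\end{equation}
The entries of $v(s):=v(s,\cdot)$ are real entire functions of bounded type in both half-planes. They might have common zeros. The kernel
\[
 K^s(z,w):=\frac{v(s,z)Jv(s,w)^T}{z-w}=K^0(z,w)+\int_0^sv(s',z)H_\infty(s')v(s',w)^T\,ds'
\]
satisfies $K^s(z,\bar z)>0$ for non-real $z$. So the two entries of $v(s)$ are linearly independent, and their quotient is a Nevanlinna function.

\step2{We define the scale $\sigma(s)$ of the limit.}
Fix $S<\infty$. By Hurwitz's theorem, the number of rescaled eigenvalues in $[-1,1]$ is bounded, for large $k$, over all positions $s\le S$ and all boundary vectors. Hence, if $\lambda$ is large, the elements provided by Lemma~\ref{scales}(b) eventually have position greater than $S$. It follows that elements $b_k'\ge b_k$ of bounded position tend to $a$. By the bound on the number of eigenvalues, $\tau(b_k')/\tau_k$ is bounded for them.

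Let $\Gamma$ be the set of all subsequential limits $(s,e)$ of the pairs
\[
 \bigl(\text{position of }b_k',\ \pm\tilde e_k'/|\tilde e_k'|\bigr),\qquad b_k'\ge b_k .
\]
This set is closed, and each of its fibres $\Gamma_s$ is non-empty. Let $(s,e)\in\Gamma$, and assume that $\tau(b_k')/\tau_k\to\sigma$ along the corresponding subsequence. By \eqref{uscale} and Hurwitz's theorem, $v(s)e$ has the same zeros, with multiplicities, as some $\zeta(\sigma\,\cdot)f$. Both functions are real and of bounded type. After multiplying $f$ by a constant, we therefore have
\begin{equation}\label{key}
 v(s,z)e=\zeta(\sigma z)f,\qquad f\in\ran P\setminus\{0\}.
\end{equation}
For different $e$ the zeros of $v(s)e$ interlace, apart from common ones. So, by Lemma~\ref{model}(b), the number $\sigma=\sigma(s)$ depends only on $s$. We have $\sigma(0)=1$, and $\sigma$ is non-decreasing by Lemma~\ref{scales}(a). It is also continuous. Indeed, if $(s_n,e_n)\to(s,e)$ in $\Gamma$, then $v(s)e\in V_{\sigma'}$ for every accumulation point $\sigma'$ of $\sigma(s_n)$.

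Consider the closed set
\[
 D:=\{s\ge0:\text{both entries of }v(s)\text{ belong to }V_{\sigma(s)}\}.
\]
In Steps 3--5 we show that $D=[0,\infty)$.

\step3{On each component of $[0,\infty)\setminus D$, the Hamiltonian is a constant $ee^T$.}
If $\Gamma_s$ contains two independent vectors, then $s\in D$ by \eqref{key}. So on a component we have $\Gamma_s=\{\pm e(s)\}$, and $e(\cdot)$ can be chosen continuous because $\Gamma$ is closed. For a.e.\ $s$, the reparameterised $H_k(s)$ is a convex combination of matrices $\tilde e\tilde e^T/|\tilde e|^2$ that come from elements of $\fB$ at position $s$. It therefore converges to $e(s)e(s)^T$. Thus $H_\infty=ee^T$ a.e.\ on the component. Set $F_s:=v(s)e(s)$.

Suppose that $e(\cdot)$ is not constant near some point $s$ of the component. Choose $s_n\to s$ such that $\delta_n:=|e(s_n)-e(s)|$ is positive and is the maximum of $|e(s')-e(s)|$ for $s'$ between $s$ and $s_n$. By \eqref{vode},
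\[
 F_{s_n}(z)-F_s(z)=v(s,z)\bigl(e(s_n)-e(s)\bigr)-z\int_s^{s_n}F_{s'}(z)\,e(s')^TJe(s_n)\,ds' .
\]
Since $|e(s')^TJe(s_n)|\le2\delta_n$, the integral is $o(\delta_n)$. Hence, along a subsequence,
\begin{equation}\label{secant}
 (F_{s_n}-F_s)/\delta_n\to\pm v(s)Je(s)\qquad\text{locally uniformly.}
\end{equation}
We claim that this limit lies in $V_{\sigma(s)}$.

Let $\kappa>0$. The vector $v(s)$ has exponential type $\kappa\sigma(s)$, because the quotient of its entries is a Nevanlinna function. As $\det H_\infty=0$ on the component, (F2) shows that this type does not increase there. So $\sigma$ is constant on the component, and all $F_{s_n}$ lie in $V_{\sigma(s)}$.

Let $\kappa=0$. Then \eqref{key} reads $F_{s'}=c(s')A(\sigma(s')\,\cdot)$, where $c(s')=F_{s'}(0)\ne0$ is continuous. The partial derivatives of $(c,\sigma)\mapsto cA(\sigma z)$ are $A(\sigma z)$ and $czA'(\sigma z)=(c\gamma/\sigma)B(\sigma z)$. They form a basis of $V_\sigma$. So every limit of secants as in \eqref{secant} lies in $V_{\sigma(s)}$.

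The claim follows. It implies $s\in D$, a contradiction. Hence $e$ is constant on the component. Let $s_1<s_2\le\infty$ be its endpoints. By \eqref{vode}, the function $F:=v(s)e$ does not depend on $s$ there. So neither does $\sigma$, and
\begin{equation}\label{indiv}
 v(s,z)=v(s_1,z)-(s-s_1)\,zF(z)\,e^TJ,\qquad K^s(z,w)=K^{s_1}(z,w)+(s-s_1)F(z)F(w).
\end{equation}

\step4{There is no bounded component.}
If $s_2<\infty$, then $s_2\in D$, and $K^{s_2}$ is a multiple of $K_*(\sigma\,\cdot,\sigma\,\cdot)$. By \eqref{key} and Lemma~\ref{model}(c), we have $K^{s_2}(iy,-iy)=o(|F(iy)|^2)$. Now \eqref{indiv} gives $K^{s_1}(iy,-iy)<0$ for large $y$, which is impossible.

\step5{There is no unbounded component.}
Suppose that $s_2=\infty$. Take $\lambda>\sigma(s_1)=\sup\sigma$, and choose $b_k'$ as in Lemma~\ref{scales}(b). By Step 2, the positions of $b_k'$ tend to infinity. Along a subsequence, $\tau_k(Z_{b_k'}-\xi_k)$ converges to the zero set of some $\zeta(\lambda\,\cdot)f_\lambda$.

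Let $x$ be a zero of $F$, and put $f_s:=-Je+(s-s_1)x\,e$. By \eqref{indiv},
\[
 \frac{v(s,z)f_s}{s-s_1}\to(x-z)F(z)\qquad\text{as } s\to\infty .
\]
The limit has a double zero at $x$. Given $\varepsilon>0$, we can therefore fix $s$ such that $v(s)f_s$ has two zeros within $\varepsilon$ of $x$. For large $k$, the $k$-th system, truncated at position $s$ with boundary vector $f_s$, then has two eigenvalues in $(x-\varepsilon,x+\varepsilon)$. By Lemma~\ref{sturm}, this interval also meets $\tau_k(Z_{b_k'}-\xi_k)$. Since $\varepsilon$ is arbitrary, $\zeta(\lambda x)f_\lambda=0$.

Apply this to two different zeros $x,x'$ of $F$. It gives $K_*(\lambda x,\lambda x')=0$ for every $\lambda>\sigma(s_1)$. By analyticity in $\lambda$ we get $K_*(0,0)=0$, a contradiction.

\step6{We compute the limit.}
We now know that $v(s,z)=\zeta(\sigma(s)z)C(s)$ for all $s\ge0$, with a continuous real matrix $C(s)$. Positivity of $K^s$ gives $\det C(s)>0$. By \eqref{ode}, the derivative of the map $(\sigma,C)\mapsto\zeta(\sigma z)C$ in a direction $(\dot\sigma,\dot C)$ is
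\begin{equation}\label{deriv}
 \zeta(\sigma z)\Bigl(\dot C+\frac{\dot\sigma}\sigma\Lambda C\Bigr)-z\zeta(\sigma z)\,\dot\sigma PJC .
\end{equation}
As $A,B,zA,zB$ are independent, this vanishes only for $(\dot\sigma,\dot C)=0$. So the map is an immersion. Since $v$ is locally Lipschitz in $s$, the same is true of $\sigma$ and $C$. Comparing \eqref{deriv} with \eqref{vode}, we obtain, a.e.,
\[
 C'=-\frac{\sigma'}\sigma\Lambda C,\qquad H_\infty=\sigma'\det C\cdot C^{-1}PC^{-T}.
\]
Thus $C=\sigma^{-\Lambda}C(0)$ and $\det C=c\,\sigma^{\beta-1}$, where $c:=\det C(0)$. In particular, $H_\infty$ is $\sigma'$ times a continuous function of $\sigma$. Since $\tr H_\infty=1$, the function $\sigma$ is strictly increasing and unbounded. Moreover,
\[
 K^s(z,w)=c\,\sigma(s)^\beta K_*(\sigma(s)z,\sigma(s)w).
\]
Let $b_k'$ be as in the statement. Its position is bounded, by Lemma~\ref{scales}(a) and because $\sigma$ is unbounded. By Step 2, the position converges to the unique $s$ with $\sigma(s)=\lambda$. Now \eqref{rigidK} follows from \eqref{uscale}.

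For the sine model we have $\Lambda=0$ and $\det P=\pi^2$. Hence $C$ is constant, and $\int_0^sH_\infty=\pi(\sigma(s)-1)N_0$ with a positive matrix $N_0$ of determinant one. This is \eqref{rigidM}, once $R_k$ is replaced by $N_0^{-1/2}R_k$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of (i)$\Rightarrow$(iii) in Theorem~\ref{main}}

The eigenvalues follow the sine model with $\tau=1/(x_1-x_0)$. We add up the increments \eqref{rigidM} over geometrically growing scales. For a positive matrix $Y$, let $O(\delta)Y$ denote a symmetric matrix between $-C\delta Y$ and $C\delta Y$, where $C$ is an absolute constant.

Fix a small $\varepsilon>0$. Lemma~\ref{scales} and Proposition~\ref{rigid} apply to every sequence $(b_k,\xi_k)$. Arguing by contradiction, we therefore find a neighbourhood $U$ of $a$ with the following property. For all $\xi\in X$ and all $b\le b'$ with times $t,t'\in U$, we have $\tau(b')\ge\tau(b)/2$ and
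\begin{equation}\label{incr}
 M(t')-M(t)=\pi\bigl(\tau(b')-\tau(b)\bigr)N_b+O(\varepsilon\tau(b))N_b\qquad\text{if }\tau(b')\le15\tau(b).
\end{equation}
Here $N_b$ is positive, has determinant one, and depends only on $b$ and $\xi$. Along the subsequences of Proposition~\ref{rigid} it is $R_k^{-1}R_k^{-T}$.

By Lemma~\ref{scales}(b), every $b_0$ close to $a$ starts a chain $b_0\le b_1\le\dots$, with times $t_i\in U$, such that $\tau_i:=\tau(b_i)$ satisfies $\frac32\le\tau_{i+1}/\tau_i\le\frac52$. If $a=L$, the chain is infinite and tends to $L$. If $a=0$, it can be continued until $\tau_i$ exceeds a fixed positive number. Write $N_i:=N_{b_i}$.

Compute $M(t_{i+2})-M(t_{i+1})$ from \eqref{incr} in two ways, starting from $b_i$ and from $b_{i+1}$. This gives $N_{i+1}=N_i+O(\varepsilon)N_i$. For small $\varepsilon$ we have $\sum_{j\le i}\tau_j\bigl((1+C\varepsilon)^{i-j}-1\bigr)=O(\varepsilon\tau_i)$. So summation of \eqref{incr} yields
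\begin{equation}\label{sum}
 M(t')-M(t_0)=\pi\bigl(\tau(b')-\tau_0\bigr)N_i+O(\varepsilon\tau_i)N_i\qquad\text{if } b'\ge b_i,\ t'\in U,\ \tau(b')\le15\tau_i .
\end{equation}

Let $b=(t,e)$ be close to $a$. We claim that $b_0$ can be chosen so that
\[
 M(t_0)\le\varepsilon M(t),\qquad\tau_0\le\varepsilon\tau(b).
\]
If $a=0$, this holds for $t_0$ small, because $M(t)>0$. If $a=L$, keep $b_0$ fixed. Then $M(t_0)$ and $\tau_0$ are bounded on $X$. By \eqref{sum}, the smallest eigenvalue of $M(t)$ tends to infinity for each $\xi$, and by Dini's theorem it does so uniformly. This proves the claim.

Let $i$ be the last index with $b_i\le b$. Then $\tau_i/2\le\tau(b)\le5\tau_i$. From \eqref{sum} we obtain
\[
 M(t')=\pi\tau(b')\bigl(N_i+O(\varepsilon)N_i\bigr)\qquad\text{for } b'\ge b\text{ with }t'\in U,\ \tau(b')\le3\tau(b).
\]
Taking $b'=b$ shows that $d(t)\sim\pi\tau(b)$ uniformly. Hence, near $a$, the formula applies whenever $t\le t'$ and $d(t')\le2d(t)$. It then gives $N(t')=N(t)+O(\varepsilon)N(t)$, which is (iii).\qed

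\subsection{The remaining implications}

By (F1), Hamiltonians $H_k$ with primitives $M_k$ satisfy $q_{H_k}\to i$ if and only if
\begin{equation}\label{conf}
 M_k(t)-\tfrac12\tr M_k(t)\,I\to0\quad\text{uniformly on }\{t:\tr M_k(t)\le S\},\ \text{for every }S .
\end{equation}

\step1{{\rm(ii)} implies {\rm(iii)}.}
Put $n(r):=\mu((\xi-r,\xi+r))$. For $r$ near $r_a$ we have $n(2r)\le2^{3/2}n(r)$, uniformly in $\xi$. Iteration gives $n(\lambda r)\le C\lambda^{3/2}n(r)$ for $\lambda\ge1$, as long as $\lambda r$ stays in that range.

If $a=L$, it also gives $n(r)\ge cr^{3/2}$. The linear term in the Herglotz representation, and the part of $\mu$ at a fixed distance from $\xi$, then contribute only $O(r)=o(n(r)/r)$ to $\IM q_H(\xi+rz)$. If $a=0$, there is no linear term, because $H$ does not begin with an indivisible interval. In both cases (ii) and the Poisson integral give
\[
 \IM q_H(\xi+rz)\sim\frac{\pi n(r)}{2r},
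\]
uniformly in $\xi$ and locally uniformly in the upper half-plane.

Let $t_k,t_k'\to a$ be as in (iii), let $\xi_k\in X$, and set $r_k:=1/d(t_k)$. Choose $R_k$ upper triangular with $R_k\star q_H(\xi_k+ir_k)=i$. By \eqref{qscale}, the Weyl coefficients of $H_k:=r_kR_kH^{\xi_k}R_k^T$ tend to $i$. So \eqref{conf} holds. Since $\det M_k(t_k)=1$ and $\det M_k(t_k')\le4$, the traces at these two points are bounded. Hence both matrices are asymptotically multiples of $I$, which proves (iii).

\step2{{\rm(iii)} implies {\rm(ii)} and {\rm(iv)}.}
Let $\xi_k\in X$, $t_k\to a$ and $r_k:=1/d(t_k)$. Every sequence $r_k\to r_a$ arises in this way. Choose $R_k$ upper triangular with $R_kN(t_k)R_k^T=I$, and define $H_k$ as in Step 1. Iterating (iii), we see that
\[
 M_k(t)=\frac{d(t)}{d(t_k)}\,(I+o(1))
\]
uniformly while $d(t)/d(t_k)$ stays in a compact subset of $(0,\infty)$. Together with the monotonicity of $M_k$, this gives \eqref{conf}.

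By (F1), the spectral measures of $H_k$ converge vaguely to $dx/\pi$. This is (ii). Also by (F1), the second row of the fundamental solution of $H_k$ at $t_k$ tends to $(-\sin z,\cos z)$. By \eqref{uscale},
\[
 r_k(R_k)_{22}^2\,K_{t_k}(\xi_k+r_kz,\xi_k+r_kw)\to\frac{\sin(z-w)}{z-w}.
\]
This is (iv) with $\tau=d/\pi$. Multiplying this limit at $z=w=0$ by the mass that the spectral measure of $H_k$ gives to $(-\frac\pi2,\frac\pi2)$, we obtain the last relation in \eqref{spacing}.

\step3{{\rm(iv)} implies {\rm(i)}.}
This is Lemma~\ref{FL}. It applies to all boundary conditions and gives $x_{j+1}-x_j\sim1/\tau$. The proof of Theorem~\ref{main} is complete.\qed

\subsection{Proof of Theorem~\ref{classes}}

We use \cite[Theorem~1.11]{ELW}, which states that the following two conditions are equivalent.
\begin{enumerate}[label=(E\arabic*)]
\item For some function $g$ that is regularly varying at $\infty$ with index $\beta>0$, the products $g(1/r)\mu((\xi-r,\xi))$ and $g(1/r)\mu([\xi,\xi+r))$ have finite limits $c_-$ and $c_+$ as $r\to0$, not both zero.
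\item For some regularly varying $h$ of positive index, the left-hand side of \eqref{klimit} with $\tau=h(K_t(\xi,\xi))$ converges locally uniformly to a kernel that is not identically $1$.
\end{enumerate}
In this case $h$ has index $1/\beta$, and the limit is the kernel of a model with parameter $\beta$ and with $c_-/c_+=e^{\pi\beta\gamma/\kappa}$.

A dilation of $K_*$ multiplies $\kappa$ and $\gamma$ by the same factor. So the converse part of the theorem follows from this result and Lemma~\ref{FL}. Moreover, once $\beta$ is known, $K_*$ determines $\kappa$ (its exponential type) and $\gamma$ (since $\partial_zK_*(0,0)=\beta\gamma/(1+\beta)$). It therefore remains to prove \eqref{klimit}, and to show that $\tau(b)\sim h(K_t(\xi,\xi))$ with $h$ regularly varying of index $1/\beta$.

\step1{We remove the factors $g_k$ near the origin.}
By Lemma~\ref{scales} there is a chain $b_0\le b_1\le\dots$ tending to $L$, with times $t_i$, such that $\tau_i:=\tau(b_i)$ satisfies $\tau_{i+1}/\tau_i\to2$. Choose $\delta>0$ with $K_*(z,z)\ne0$ for $|z|\le\delta$, and set
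\[
 Q_i(z):=\frac{K_{t_i}(\xi+z,\xi+z)}{K_*(\tau_iz,\tau_iz)},\qquad|z|\le\delta/\tau_i .
\]
Apply \eqref{rigidK} with $\lambda=1$ and $\lambda=2$ along arbitrary subsequences. It shows that $Q_i$ is zero-free for large $i$, and that $Q_{i+1}/Q_i\to2^\beta$ uniformly on $|z|\le\delta/\tau_{i+1}$. Let $\varepsilon_i$ be the maximum of $|\log(Q_i(z)/Q_i(0))|$ over $|z|\le\delta/\tau_i$. By Schwarz's lemma,
\[
 \varepsilon_{i+1}\le\frac{\tau_i}{\tau_{i+1}}\,\varepsilon_i+o(1).
\]
Hence $\varepsilon_i\to0$. Consequently, when Proposition~\ref{rigid} is applied to a subsequence of the chain, we have $g_k(z)/g_k(0)\to1$ uniformly on $|z|\le\delta$.

\step2{We conclude.}
Let $b_k'\to L$ be arbitrary, and let $i(k)$ be the last index with $b_{i(k)}\le b_k'$. Fix $p\in\mathbb N$, and apply Proposition~\ref{rigid} to the sequence $b_{i(k)-p}$. Along a subsequence, the ratio $\tau(b_k')/\tau_{i(k)-p}$ tends to some $\lambda\in[2^p,2^{p+1}]$. By \eqref{rigidK} and Step 1, the relation \eqref{klimit} holds along this subsequence, locally uniformly for $|z|,|w|<2^p\delta$. As $p$ is arbitrary, \eqref{klimit} follows.

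At $z=w=0$, formula \eqref{rigidK} shows that $K_{t'}(\xi,\xi)/K_t(\xi,\xi)\sim(\tau(b')/\tau(b))^\beta$ whenever $b\le b'$ tend to $L$ with $\tau(b')/\tau(b)$ bounded. For large $i$ define $h(K_{t_i}(\xi,\xi)):=\tau_i$, and interpolate so that $\log h(x)$ is piecewise linear in $\log x$. The slopes tend to $1/\beta$. Hence $h$ is regularly varying with index $1/\beta$, and $\tau(b)\sim h(K_t(\xi,\xi))$.\qed

\section{Scalar equations}\label{sec:scalar}

\subsection{Orthogonal polynomials}

\begin{proof}[Proof of Corollary~\ref{oprl}]
A determinate measure $\mu$ is the spectral measure of a Hamiltonian on $(0,\infty)$ that equals a constant $e_ne_n^T$ on each $[n,n+1)$ and satisfies $u(t,z)e_n=p_n(z)$ there; see \cite{Rem,ELS}. At $t=n$ the kernel \eqref{kernel} is $K_n$. The pairs $(t,e_{\lfloor t\rfloor})$ form a boundary family, and the sets $Z_b$ are the zero sets of the $p_n$.

In (a), the first and third conditions are therefore (i) and (ii) of Theorem~\ref{main}. They imply the second by (iv). The second implies the first by the proof of Lemma~\ref{FL}.

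In (b), the condition on the zeros says that they follow the model with $\kappa=0$ and $\beta\gamma=-\frac14$, where $\tau=j_{\beta-1,1}^2/x_{1,n}$. So it implies regular variation by Theorem~\ref{classes}. The converse is \cite[Theorem~1.9]{ELW}.
\end{proof}

\subsection{The spacing law of Erd\H os and Tur\'an}

\begin{proof}[Proof of Corollary~\ref{ETcor}]
Condition (b) excludes atoms in $(-1,1)$. Subdividing into equal intervals, one sees that it is equivalent to (ii) of Theorem~\ref{main} for all compact $X\subseteq(-1,1)$. Condition (a) gives (i) for all such $X$. Thus (a) implies (b).

Assume (b), and put $m(\xi,\ell):=\mu((\xi-\ell/2,\xi+\ell/2))$. By Theorem~\ref{main}, the gaps near $\xi$ are asymptotic to $1/\tau_n(\xi)$, where
\begin{equation}\label{Km}
 K_n(\xi,\xi)\,m(\xi,1/\tau_n(\xi))\to1 .
\end{equation}
Also $m(\xi,\lambda\ell)/m(\xi,\ell)\to\lambda$ as $\ell\to0$, and
\begin{equation}\label{potter}
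 m(\xi,\lambda\ell)\le C\lambda^{3/2}m(\xi,\ell),\qquad\lambda\ge1,\ \ell>0 .
\end{equation}
All this is locally uniform in $\xi\in(-1,1)$. We must show that $\tau_n(\xi)\sim n/(\pi\sqrt{1-\xi^2})$.

\step1{The lower bound for $\tau_n$.}
Write $\xi=\cos\theta_0$. Take an even $\phi\in C_c^\infty(-1,1)$ with $\int\phi\ne0$, and let $\hat\phi(s):=\int\phi(t)e^{its}\,dt$. Define a polynomial of degree less than $n$ by
\[
 T_n(\cos\theta):=\frac2n\sum_{k\in\mathbb Z}\phi(k/n)\cos k\theta_0\cos k\theta .
\]
By Poisson summation, $T_n(\xi+s\sin\theta_0/n)\to\hat\phi(s)$ and $|T_n(x)|\le C(1+n|x-\xi|)^{-2}$ on $[-1,1]$. The extremal property of $K_n$, together with (ii) and \eqref{potter}, gives
\[
 \frac1{K_n(\xi,\xi)}\le\frac{\int T_n^2\,d\mu}{T_n(\xi)^2}\sim m\Bigl(\xi,\frac{\sin\theta_0}n\Bigr)\frac{2\pi\int\phi^2}{(\int\phi)^2}.
\]
The last factor can be made arbitrarily close to $\pi$. By \eqref{Km}, we get $\tau_n(\xi)\ge(1+o(1))\,n/(\pi\sin\theta_0)$.

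\step2{The upper bound for $\tau_n$.}
Let $E=[-c,c]$ with $|\xi|<c<1$. The restriction of $\mu$ to a slightly larger interval is doubling. For a doubling measure on an interval, the kernel at interior points $x$ is comparable to the reciprocal of the mass of $(x-\frac1n,x+\frac1n)$, locally uniformly; see \cite{MT00,To05}. Restricting a measure increases the kernel, so $K_n(x,x)\le C/m(x,1/n)$ on $E$. By \eqref{Km}, the quotient $\tau_n(\xi)/n$ is bounded.

Consider a sequence along which $\xi\to\xi_*\in(-c,c)$ and $\tau_n(\xi)/n\to T$. By Step 1 we have $T>0$. Let $P_n:=K_n(\cdot,\xi)/K_n(\xi,\xi)$. The Cauchy--Schwarz inequality, \eqref{Km} and \eqref{potter} give
\[
 |P_n(x)|^2\le\frac{K_n(x,x)}{K_n(\xi,\xi)}\le C(1+n|x-\xi|)^{3/2},\qquad x\in E .
\]
By (iv), $P_n(\xi+z/n)\to\sin(\pi Tz)/(\pi Tz)$. So $P_n$ has a zero $y_n$ with $n(y_n-\xi)\to1/T$, and the polynomials $P_n(x)/(n(x-y_n))$ are uniformly bounded on $E$. The Bernstein--Walsh inequality at the point $\xi+iy/n$ gives, in the limit,
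\[
 \frac{\sinh(\pi Ty)}{\pi Ty\,|iy-1/T|}\le C\exp\frac{y}{\sqrt{c^2-\xi_*^2}},\qquad y>0 .
\]
Hence $\pi T\le(c^2-\xi_*^2)^{-1/2}$. Letting $c\to1$ completes the proof.
\end{proof}

\subsection{Sturm--Liouville equations}

Consider $-(py')'+qy=zwy$ on $(0,L)$, with $w>0$, regular at $0$ and in the limit point case at $L$. As in \cite[Section~6.1]{LPW}, it is a canonical system with $H=ee^T$. Here $e=\sqrt w\,(y_1,y_2)^T$, where $y_1,y_2$ are the solutions for $z=0$ with $(y_1,py_1')(0)=(1,0)$ and $(y_2,py_2')(0)=(0,-1)$. The pairs $(t,e(t))$ form a boundary family, the set $Z_{(t,e(t))}$ is the Dirichlet spectrum on $(0,t)$, and $\mu$ is the Dirichlet spectral measure. Theorem~\ref{main} thus has the following consequence.

\begin{corollary}
The Dirichlet eigenvalues on $(0,t)$ have clock spacing at $\xi\in\R$ as $t\to L$, in the sense of Theorem~\ref{main}{\rm(i)}, if and only if $\mu(\{\xi\})=0$ and $\mu((\xi,\xi+r))\sim\mu((\xi-r,\xi))$ is regularly varying at $0$ with index $1$.
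\end{corollary}

\end{document}
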